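\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Claim}{Claim}

\def\NN{\mathbb N}\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\EE{\mathbb E}
\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cJ{\mathcal J}\def\cR{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Pesin's entropy formula for infinite lattice systems via the variational approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Pesin's entropy formula per unit volume for $\mathcal C^{1+\alpha}$ dynamics on an infinite lattice: the space-time entropy of an invariant Gibbs state, or of any invariant measure of full dimension, equals the density of positive Lyapunov exponents. Neither hyperbolicity nor weak coupling is assumed. It follows that the infinite chain of standard maps with coupling $\kappa$ has space-time entropy at least $\log(|\kappa|/2)$. For dissipative lattices we estimate the entropy of the limits of the Lebesgue measure.
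\end{abstract}

\section{Introduction}

Two classical theorems tie the entropy of a smooth map of a compact manifold to its Lyapunov exponents. The entropy of an invariant measure never exceeds the sum of its positive exponents \cite{Rue78}. The two numbers agree when the map is $\mathcal C^{1+\alpha}$ and the measure is absolutely continuous \cite{Pes77,Man81}.

For a system with infinitely many interacting components, such as a coupled map lattice or a lattice of classical spins, both quantities have to be measured per unit volume. Ruelle \cite{Rue82} suggested that the exponents of an extended system have a density, and this was observed numerically \cite{LPR86}. Sinai \cite{Sin96} proposed to define the density by sending the volume to infinity before the time. The matching entropy is that of the space-time translations, which Sinai and Chernov \cite{SC82} studied for the gas of hard spheres. Physicists routinely identify the entropy density with the density of positive exponents. The problem we solve is whether this identity holds for the infinite system.

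\medskip

Let $M\subset\RR^b$ be a compact connected smooth submanifold without boundary, of dimension $d\ge1$. Let $P_z$ be the orthogonal projection onto $T_zM$. The shifts $(\sigma^jx)_i=x_{i+j}$ act on the compact space $\Omega=M^{\ZZ^D}$. Fix $0<\alpha\le1$. A continuous map $F:\Omega\to\Omega$ commuting with the shifts is called a \emph{$\mathcal C^{1+\alpha}$ lattice map} if each coordinate $F_i$ is differentiable in each variable $x_j$, and if the $b\times b$ matrices $A_{ij}(x)=\partial_{x_j}F_i(x)\circ P_{x_j}$ satisfy
\begin{equation}\label{e.reg}
\|A_{ij}(x)\|\le w(i-j),\qquad
\|A_{ij}(x)-A_{ij}(y)\|\le w(i-j)\sum_k w(i-k)|x_k-y_k|^\alpha
\end{equation}
for some weight $w(j)=Ce^{-c|j|}$ with $C,c>0$. Every $\mathcal C^{1+\alpha}$ map of finite range qualifies. So does the time-one map of a shift-invariant $\mathcal C^2$ vector field of finite range, by Gronwall's lemma applied to the first two variational equations. All measures are Borel probabilities, and \emph{invariant} means invariant under $F$ and under the shifts.

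For a finite partition $\cP$ of $M$ and a finite set $E\subset\NN\times\ZZ^D$, let $\cP^E$ be the partition of $\Omega$ which records the atoms containing $F^n(x)_i$ for $(n,i)\in E$. The \emph{space-time entropy} of an invariant measure is
$$h(\mu)=\sup_{\cP}h(\mu,\cP),\qquad h(\mu,\cP)=\lim_{p\to\infty}p^{-D-1}H_\mu\big(\cP^{[0,p)^{D+1}}\big).$$
It is the Kolmogorov--Sinai entropy of the action of $\NN\times\ZZ^D$ \cite{Con72}.

Put $\Lambda=\{0,\dots,L-1\}^D\simeq(\ZZ/L\ZZ)^D$ and $V=L^D$. We identify $M^\Lambda$ with the set of $L$-periodic configurations, and write $f_L$ for the restriction of $F$ to this set. For a shift-invariant measure $m$, we write $m_L$ for its marginal on $M^\Lambda$. For a linear map $B$ with singular values $s_1,s_2,\dots$ let
$$\Psi(B)=\sum_k\log^+s_k=\log\max_{k\ge0}\|\wedge^kB\|.$$
The \emph{density of positive exponents} of an invariant measure $\mu$ is
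$$\Sigma^+(\mu)=\lim_{n\to\infty}\frac{\Sigma_n(\mu)}n,\qquad\text{where}\quad
\Sigma_n(m)=\lim_{L\to\infty}\frac1V\int\Psi(Df_L^n)\,dm_L .$$
Both limits exist (Subsection \ref{ss.periodic}). See \cite{BHL21} for a multiplicative ergodic theorem suited to such densities.

Natural invariant measures on $\Omega$ are in general singular with respect to the product of the volumes, so absolute continuity needs a substitute. Let $\cQ_\delta$ be the partition of $M$ by the half-open cubes of the grid $\delta\ZZ^b$. A shift-invariant measure $m$ has \emph{full dimension} if
$$\lim_{\delta\to0}\frac1{\log(1/\delta)}\lim_{L\to\infty}\frac1VH_m\big(\cQ_\delta^{\{0\}\times\Lambda}\big)=d .$$
This holds whenever $m_L$ has a density bounded by $e^{CV}$, because $\cQ_\delta$ has $O(\delta^{-d})$ atoms, each of volume $O(\delta^d)$. Hence it holds for the product of the normalized volumes, and for every shift-invariant Gibbs state of a bounded summable interaction.

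\medskip

To our knowledge, an entropy formula for such systems was available in two cases. For weak couplings of uniformly expanding or hyperbolic maps, the setting of Bunimovich and Sinai \cite{BS88}, it is due to Dolgopyat \cite{Dol97} and Jiang \cite{Jia99}. For linear maps of $(\RR/\ZZ)^{\ZZ^D}$ it is contained in the Mahler measure formula of Lind, Schmidt and Ward \cite{LSW90}. Applying Pesin's theorem to $f_L$ does not settle the general case. The partition and the time needed to see the entropy of $f_L$ are not controlled as $L$ grows, and $\mu_L$ need not be invariant under $f_L$.

\begin{theoremalph}\label{t.pesin}
Let $F$ be a $\mathcal C^{1+\alpha}$ lattice map and $\mu$ an invariant measure. Then $h(\mu)\le\Sigma^+(\mu)$. If $\mu$ has full dimension, then
$$h(\mu)=\Sigma^+(\mu).$$
\end{theoremalph}

Here are three special cases.
\begin{enumerate}[i.]
\item For $D=0$ we recover the theorems of Ruelle and Pesin.
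\item Let $F$ be the convolution by a nonzero integer Laurent polynomial $u$ on $(\RR/\ZZ)^{\ZZ^D}$. The Haar measure has entropy $\int\log^+|u|$, the integral being over the unit torus. This agrees with \cite{LSW90}.
\item Let $F$ be the time-one map of the classical Heisenberg model $\dot x_i=x_i\times\sum_{|j-i|=1}x_j$, with $M=S^2$. At any temperature, every weak limit of the periodic Gibbs measures is invariant and has full dimension. The formula holds for all of them.
\end{enumerate}

For a measure $\nu$ on $M^\Lambda$ let $\bar\nu=V^{-1}\sum_{i\in\Lambda}\sigma^i_*\nu$. Theorem \ref{t.pesin} shows that entropy which is extensive in finite volume cannot escape to small scales in the thermodynamic limit.

\begin{corollaryalph}\label{c.rings}
Let $\nu_L$ be $f_L$-invariant measures such that $\bar\nu_L$ converges to a measure $\mu$ of full dimension. Then
$\limsup_L V^{-1}h_{\nu_L}(f_L)\le h(\mu)$.
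\end{corollaryalph}

The formula also yields explicit lower bounds. Take $D=1$ and $M=(\RR/2\pi\ZZ)^2$, and consider the chain of coupled standard maps (compare \cite{KK89})
\begin{equation}\label{e.chain}
v_i'=v_i+a\sin u_i+\kappa\big(\sin(u_{i+1}-u_i)-\sin(u_i-u_{i-1})\big),\qquad u_i'=u_i+v_i' .
\end{equation}

\begin{corollaryalph}\label{c.standard}
For all real $a$ and $\kappa\ne0$, the Haar measure $\mu$ of the chain \eqref{e.chain} satisfies
$$\log(|\kappa|/2)\le h(\mu)\le\log(2+2|a|+8|\kappa|).$$
In particular its space-time entropy is positive whenever $|\kappa|>2$.
\end{corollaryalph}

The lower bound in Theorem \ref{t.pesin} comes from a statement in which the initial measure need not be invariant.

\begin{theoremalph}\label{t.limit}
Let $F$ be a $\mathcal C^{1+\alpha}$ lattice map and $m$ a shift-invariant measure of full dimension. Let $T_k\to\infty$ be such that
$$m^{(T_k)}:=\frac1{T_k}\sum_{n<T_k}F^n_*m\longrightarrow\mu\qquad\text{and}\qquad\frac{\Sigma_{T_k}(m)}{T_k}\longrightarrow\chi .$$
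Then $\chi\le\Sigma^+(\mu)$ and
$$h(\mu)\ge\chi-\frac{\Sigma^+(\mu)-\chi}{\alpha}.$$
\end{theoremalph}

Thus $\mu$ satisfies the entropy formula, which is the variational definition of an SRB measure, as soon as $\chi=\Sigma^+(\mu)$. This is the case for mostly expanding lattices, whatever the strength of the coupling.

\begin{corollaryalph}\label{c.expanding}
In the setting of Theorem \ref{t.limit}, assume that $\sup_{L,x}\|Df_L(x)^{-1}\|<\infty$. Assume also that $\mu$ has no negative exponents, in the sense that
$$\lim_{n}\frac1n\lim_L\frac1V\int\Psi\big((Df_L^n)^{-1}\big)\,d\mu_L=0.$$
Then $h(\mu)=\Sigma^+(\mu)$.
\end{corollaryalph}

For $D=0$, Theorem \ref{t.limit} should be compared with Burguet's bound for $\mathcal C^\infty$ maps \cite{Bur20}, where no correction term is needed. Correction terms of the same shape occur in the estimates of local entropy behind symbolic extensions, see Luo and Yang \cite{LY25,LY26}. These works, like the construction of Ben Ovadia and Burguet \cite{BB25}, concern a fixed finite-dimensional manifold. All our estimates must be uniform in the dimension.

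Two questions are left open. We do not prove that $V^{-1}h_{\nu_L}(f_L)$ converges, which is Ruelle's question with the limits in their original order: Corollary \ref{c.rings} gives one inequality only. And we do not treat unbounded spins, such as those of the Fermi--Pasta--Ulam chain.

\section{Lower bound for the entropy}

We prove Theorem \ref{t.limit} by the variational approach of Burguet and Yang \cite{BY23}, which builds on \cite{Bur24} and has its roots in \cite{Man81}. They bound the volume of dynamical cells by inverse Jacobians along a F\o lner family of sets of times. This Gibbs property gives the entropy formula for the limit of the corresponding empirical measures. No absolutely continuous conditional measure has to be built, which is why the method suits infinite lattices.

In \cite{BY23} the distortion is controlled by keeping only stretches of time delimited by Pliss times. An infinite lattice has no such times in general, since at each moment some sites behave badly. We select directions instead of times: we keep those in which the linearized orbit equation is well conditioned. The proof has three steps.
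\begin{itemize}
\item The entropy of $\mu$ is bounded below by the entropy of itineraries over the F\o lner boxes $[0,T)\times\Lambda$.
\item A Gibbs property holds for $N$ steps at a scale exponentially small in $N$, where the dynamics is almost linear.
\item Returning to a fixed scale loses little information. The loss is governed by the small singular values of the linearized orbit equation, hence by a determinant.
\end{itemize}
The last step borrows two known ideas. The determinant of the linearized equation is related to the exponents as in Thouless' formula (see \cite{Den11}), and a lower bound on it limits the number of small singular values, as in \cite{CS83}. The growth of information with the resolution is measured by an estimation error, as in \cite{GSV05,WV11}.

\subsection{Periodic configurations}\label{ss.periodic}

We write $f=f_L$. For $v\in(\RR^b)^\Lambda$, $|v|$ is the Euclidean norm and $|v|_\infty=\max_i|v_i|$. For $x\in M^\Lambda$, let $P_x$ be the orthogonal projection onto $T_xM^\Lambda$, and put $A^n(x)=Df^n(x)P_x$ and $A=A^1$. Constants written $C_M$ depend only on $M\subset\RR^b$. Constants written $C$ or $K$ may also depend on $F$. None depends on $L$.

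If the coordinates of a path $\gamma$ in $\Omega$ are $\mathcal C^1$ with uniformly bounded speed, then
\begin{equation}\label{e.path}
F_i(\gamma(1))-F_i(\gamma(0))=\int_0^1\sum_jA_{ij}(\gamma(t))\gamma_j'(t)\,dt .
\end{equation}
This is clear when finitely many coordinates move, and it extends by \eqref{e.reg} and the continuity of $F$. We draw two consequences. First, the iterates of $F$ are $\mathcal C^{1+\alpha}$ lattice maps, by the chain rule and because convolutions and positive powers of exponentially decaying weights decay exponentially. Second, the blocks of $A(x)$ are the sums $\sum_{j'\equiv j}A_{ij'}(x)$, congruences being modulo $L$. So they satisfy \eqref{e.reg} on $\Lambda$ with the weight $w_L(j)=\sum_{j'\equiv j}w(j')$, whose total mass does not depend on $L$.

\begin{Lemma}\label{l.taylor}
There is $K\ge2$ such that for all $L$, all $n\ge1$ and all $x,y\in M^\Lambda$,
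\begin{equation}\label{e.taylor}
\big|\big(fy-fx-A(x)(y-x)\big)_i\big|\le K\sum_kw_L(i-k)|y_k-x_k|^{1+\alpha},
\end{equation}
\begin{equation}\label{e.iterates}
\begin{gathered}
\|A^n(x)\|\le K^n,\qquad |f^ny-f^nx|_\infty\le K^n|y-x|_\infty,\\
|f^ny-f^nx-A^n(x)(y-x)|_\infty\le K^n|y-x|_\infty^{1+\alpha}.
\end{gathered}
\end{equation}
\end{Lemma}

\begin{proof}
Join $x_k$ to $y_k$ by a minimizing geodesic $\gamma_k$ parametrized by $[0,1]$, and put $t_k=|y_k-x_k|$. Then $|\gamma_k'|\le C_Mt_k$ and $|\gamma_k'-(y_k-x_k)|\le C_Mt_k^2$. By \eqref{e.path} and \eqref{e.reg}, the left side of \eqref{e.taylor} is at most
$$C\sum_{j,k}w_L(i-j)w_L(i-k)\,t_k^\alpha t_j+C\sum_jw_L(i-j)\,t_j^2 .$$
Since $t_k^\alpha t_j\le t_k^{1+\alpha}+t_j^{1+\alpha}$ and $M$ is bounded, \eqref{e.taylor} follows.

The row sums and column sums of the norms of the blocks of $A(x)$ are at most $\sum w$. So $A(x)$ is uniformly bounded for both norms, and \eqref{e.iterates} holds for $n=1$. Let $K_0\ge1$ be a common constant for these bounds. The first two inequalities of \eqref{e.iterates} iterate directly. The best constant $e_n$ in the third satisfies $e_{n+1}\le K_0e_n+K_0^{1+2n}$, so $e_n\le(2K_0^2)^n$.
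\end{proof}

The next lemma is proved in the appendix.

\begin{Lemma}\label{l.volume}
\begin{enumerate}[(a)]
\item For every shift-invariant measure $m$, we have $\bar m_L\to m$.
\item For $n\ge1$ and a continuous $u:[0,\infty)\to\RR$, there is a continuous function $\psi$ on $\Omega$ with the following property. If $\nu_L$ are measures on $M^\Lambda$ and $\bar\nu_L\to\nu$, then
$$\frac1V\int\tr u\big(A^n(x)^*A^n(x)\big)\,d\nu_L(x)\longrightarrow\int\psi\,d\nu .$$
\end{enumerate}
\end{Lemma}

Taking $u=\frac12\log^+$, we see that $\Sigma_n(m)$ exists, and is affine and continuous in $m$. Moreover $V^{-1}\int\Psi(Df^k(f^nx))\,dm_L\to\Sigma_k(F^n_*m)$. As $\Psi(BB')\le\Psi(B)+\Psi(B')$, we get
\begin{equation}\label{e.subadd}
0\le\Sigma_n(m)\le dn\log K,\qquad\Sigma_{n+k}(m)\le\Sigma_n(m)+\Sigma_k(F^n_*m).
\end{equation}
Hence $\Sigma^+(\mu)$ exists for invariant $\mu$. Now cut $[0,q)$ into blocks of length $p$ and two shorter end pieces, and average over the $p$ possible offsets. This gives
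\begin{equation}\label{e.average}
\Sigma_q(m)\le\frac1p\sum_{n<q}\Sigma_p(F^n_*m)+2pd\log K .
\end{equation}

\subsection{F\o lner empirical measures}

\begin{Lemma}\label{l.folner}
Let $m$, $T_k$ and $\mu$ be as in Theorem \ref{t.limit}. Let $\cP$ be a finite partition of $M$ whose boundary is null for the law of $x_0$ under $\mu$. Then
$$\limsup_{k\to\infty}\limsup_{L\to\infty}\frac1{T_kV}H_{m_L}\big(\cP^{[0,T_k)\times\Lambda}\big)\le h(\mu).$$
\end{Lemma}

\begin{proof}
Let $E=[0,p)^{D+1}$, $L\ge p$ and $T=T_k>p$. Consider the translates $(n,i)+E$ with $0\le n<T$ and $i\in\Lambda$, read modulo $L$ in space. They cover each point of $[p,T)\times\Lambda$ exactly $p^{D+1}$ times. Shearer's inequality \cite{CGFS86} says that if every variable belongs to at least $r$ of some given groups, then $r$ times the joint entropy is at most the sum of the entropies of the groups. With the concavity of entropy, it gives
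$$\frac1{TV}H_{m_L}\big(\cP^{[0,T)\times\Lambda}\big)\le\frac pT\log\#\cP+p^{-D-1}H_{\nu_{T,L}}(\cP^E),\qquad
\nu_{T,L}=\frac1T\sum_{n<T}F^n_*\bar m_L .$$
The measures $\nu_{T_k,L}$ tend to $m^{(T_k)}$ as $L\to\infty$, and these tend to $\mu$. Since $\mu$ is invariant, the boundary of $\cP^E$ is $\mu$-null, so $\nu\mapsto H_\nu(\cP^E)$ is continuous at $\mu$. The double upper limit is therefore at most $p^{-D-1}H_\mu(\cP^E)$. Let $p\to\infty$.
\end{proof}

\subsection{Gibbs property at a microscopic scale}

For $x\in M^\Lambda$ let
$$B_N(x,\rho)=\{y\in M^\Lambda:\ |y-x|_\infty\le\rho,\ |f^Ny-f^Nx|_\infty\le\rho\}.$$

\begin{Lemma}\label{l.gibbs}
There is $\rho_M>0$ such that, if $\rho\le\rho_M$ and $K^N\rho^\alpha\le1$, then
$$\Vol B_N(x,\rho)\le(C_M\rho^d)^V\,e^{-\Psi(Df^N(x))}.$$
\end{Lemma}

\begin{proof}
Choose $\rho_M$ so that, for each $z\in M$, the map $z'\mapsto P_z(z'-z)$ is injective on $\{z'\in M:|z'-z|\le\rho_M\}$ with Jacobian at least $1/2$. Then $y\mapsto v=P_x(y-x)$ is injective on $B_N(x,\rho)$, with Jacobian at least $2^{-V}$. Put $B=Df^N(x)$. By \eqref{e.iterates} we have $|v|_\infty\le\rho$ and $|Bv|_\infty\le2\rho$, so $|v|^2+|Bv|^2\le5\rho^2V$. Therefore
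$$\Vol B_N(x,\rho)\le(2e^5)^V\int_{T_xM^\Lambda}e^{-(|v|^2+|Bv|^2)/\rho^2}dv
=\frac{(2e^5)^V(\pi\rho^2)^{dV/2}}{\det(\Id+B^*B)^{1/2}},$$
and the denominator is at least $e^{\Psi(B)}$.
\end{proof}

From now on we put $\delta_N=K^{-2N/\alpha}$ and $\eta_N=K^{-N}\delta_N$.

\begin{Corollary}\label{c.micro}
For $N$ large enough, independently of $L$, every measure $\nu$ on $M^\Lambda$ satisfies
$$H_\nu\big(\cQ_{\delta_N}^{\{0,N\}\times\Lambda}\big)\ge H_\nu\big(\cQ_{\eta_N}^{\{0\}\times\Lambda}\big)-dV\log\frac{\delta_N}{\eta_N}+\int\Psi(Df^N)\,d\nu-C_MV .$$
\end{Corollary}

\begin{proof}
Write $\delta,\eta$ for $\delta_N,\eta_N$, and put $\cR=\cQ_\delta^{\{0,N\}\times\Lambda}$ and $\cR'=\cQ_\eta^{\{0\}\times\Lambda}$, seen as partitions of $M^\Lambda$. Let $k(x)$ be the number of atoms of $\cR'$ which meet $\cR(x)$, and choose one point in each of these intersections.

Consider the $|\cdot|_\infty$-balls of radius $\eta$ in $M^\Lambda$ around these points. Each has volume at least $(\eta^d/C_M)^V$. No point lies in more than $3^{bV}$ of them. By \eqref{e.iterates}, they are contained in $B_N(x,(1+\sqrt b)\delta)$. For large $N$ Lemma \ref{l.gibbs} applies to this set and gives
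$$k(x)\le C_M^V(\delta/\eta)^{dV}e^{-\Psi(Df^N(x))}.$$
Finally $H_\nu(\cR')-H_\nu(\cR)\le H_\nu(\cR'|\cR)\le\int\log k\,d\nu$.
\end{proof}

\subsection{Return to a fixed scale}

We measure the failure of additivity of $\Psi$ along an orbit by
$$\Delta_N(x)=\sum_{n<N}\Psi\big(Df(f^nx)\big)-\Psi\big(Df^N(x)\big)\ge0 .$$
The goal of this subsection is the following estimate, in which the partition depends neither on the time nor on the volume.

\begin{Theorem}\label{t.fixed}
Let $0<\beta<\alpha$. There are $\delta_*>0$ and $N_0$ such that, for every finite partition $\cP$ of $M$ of diameter at most $\delta_*$, every $N\ge N_0$, every $L$ and every measure $\nu$ on $M^\Lambda$,
\begin{align*}
H_\nu\big(\cP^{[0,N]\times\Lambda}\big)\ge{}&\int\Big(\Psi(Df^N)-\frac{\Delta_N}\beta\Big)d\nu-\Big(2+\frac d\beta\Big)NV\\
&-\Big(dV\log\frac1{\eta_N}-H_\nu\big(\cQ_{\eta_N}^{\{0\}\times\Lambda}\big)\Big)-C_MV .
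\end{align*}
\end{Theorem}

The coefficient $2+d/\beta$ does not depend on $F$, so this term will disappear when we pass to iterates.

We replace partitions by noisy observations. Let $X_0$ have law $\nu$ and let $X=(X_0,\dots,X_N)$ with $X_n=f^nX_0$. Let $Z$ be an independent standard Gaussian vector of $\RR^{bV(N+1)}$, and put $Y=X+\delta Z$. Denote by $I(\delta)$ the mutual information of $X$ and $Y$, and put
$$e(\delta)=\delta^{-2}\,\EE\big|X-\EE[X|Y]\big|^2 .$$
The theorem of Guo, Shamai and Verd\'u \cite[Theorem 2]{GSV05} states that, for any square integrable random vector $X$,
\begin{equation}\label{e.immse}
I(\delta)-I(\delta')=\int_\delta^{\delta'}e(t)\,\frac{dt}t\qquad(0<\delta<\delta').
\end{equation}

\begin{Lemma}\label{l.compare}
If $N\ge1$ and $\cP$ has diameter at most $\delta$, then
$$H_\nu\big(\cQ_\delta^{\{0,N\}\times\Lambda}\big)-C_MV\le I(\delta)\le H_\nu\big(\cP^{[0,N]\times\Lambda}\big)+NV .$$
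\end{Lemma}

\begin{proof}
Let $\cR=\cQ_\delta^{\{0,N\}\times\Lambda}$. It records $\lfloor x/\delta\rfloor$ for $2bV$ real coordinates $x$ of $X$. If $y=x+\delta z$ is the corresponding coordinate of $Y$, the integer $\lfloor x/\delta\rfloor-\lfloor y/\delta\rfloor$ has modulus at most $|z|+1$, so its entropy is bounded by an absolute constant. Thus $H(\cR|Y)\le C_MV$. The first inequality follows from $I(\delta)\ge H(\cR)-H(\cR|Y)$.

For the second one, condition on the atom of $\cP^{[0,N]\times\Lambda}$ containing $X_0$. This lowers the mutual information by at most the entropy of that partition. On each atom there is a fixed vector $c$ with $|X-c|^2\le(N+1)V\delta^2$. The conditional mutual information is at most the mean relative entropy of $\mathcal N(X,\delta^2\Id)$ with respect to $\mathcal N(c,\delta^2\Id)$. This relative entropy is $|X-c|^2/(2\delta^2)\le NV$.
\end{proof}

For any sequence $y=(y_0,\dots,y_N)$ in $M^\Lambda$, the linearized orbit equation is the operator
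$$\cJ(y):(\RR^{bV})^{N+1}\to(\RR^{bV})^N,\qquad(\cJ(y)v)_n=v_{n+1}-A(y_n)v_n\quad(0\le n<N).$$
Put $\cJ=\cJ(X)$, and let $P$ be the orthogonal projection onto $\bigoplus_{n=0}^NT_{X_n}M^\Lambda$. Since $X$ is an orbit, $\cJ$ sends tangent vectors to tangent vectors and normal vectors to normal vectors. So $P$ commutes with $\cJ^*\cJ$. Let
$$J:\bigoplus_{n=0}^NT_{X_n}M^\Lambda\longrightarrow\bigoplus_{n=1}^NT_{X_n}M^\Lambda$$
be the restriction of $\cJ$. It is onto, and its kernel has dimension $dV$.

\begin{Proposition}\label{p.denoise}
There is $C$, independent of $L$, $N$ and $\nu$, such that for $0<\delta^\alpha\le s\le1$,
$$e(\delta)\le dV+\EE\,\tr\big(s^2(JJ^*+s^2)^{-1}\big)+CNV\,\frac{\delta^\alpha}s .$$
\end{Proposition}

\begin{proof}
The conditional expectation minimizes the mean square error, so it suffices to exhibit one good estimator of $X$ from $Y$. We project $Y$ to $M$ and apply one regularized Newton step. Write $\|\xi\|_2=(\EE|\xi|^2)^{1/2}$.

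Let $\tilde Y_{n,i}$ be a point of $M$ nearest to $Y_{n,i}$, chosen measurably, and put $U=(\tilde Y-X)/\delta$. Then
\begin{equation}\label{e.U}
|U_{n,i}|\le2|Z_{n,i}|,\qquad|(U-PZ)_{n,i}|\le C_M\delta|Z_{n,i}|^2 .
\end{equation}
The first bound is the triangle inequality. When $\delta|Z_{n,i}|$ is small, the second is Taylor's formula for the nearest point projection. Otherwise it follows from the first.

Put $\tilde\cJ=\cJ(\tilde Y)$, $R=(\cJ^*\cJ+s^2)^{-1}$ and $\tilde R=(\tilde\cJ^*\tilde\cJ+s^2)^{-1}$. By the singular value decomposition,
\begin{equation}\label{e.resolvent}
\|s^2R\|\le1,\qquad\|s^2\tilde R\|\le1,\qquad\|s\cJ R\|\le1,\qquad\|s\tilde R\tilde\cJ^*\|\le1 .
\end{equation}
Let $G_n=\tilde Y_{n+1}-f(\tilde Y_n)$. Apply \eqref{e.taylor} with base point $\tilde Y_n$, and use $X_{n+1}=f(X_n)$. This gives
$$G=\delta\tilde\cJ U+r,\qquad|r_{n,i}|\le K\sum_kw_L(i-k)\,(2\delta|Z_{n,k}|)^{1+\alpha}.$$
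By Minkowski's inequality, $\|r\|_2\le C\delta^{1+\alpha}\sqrt{NV}$.

Our estimator is $\hat X=\tilde Y-\tilde R\tilde\cJ^*G$, which is a function of $Y$. With $\xi=s^2RPZ$ we have
\begin{equation}\label{e.error}
\begin{aligned}
\frac{\hat X-X}\delta&=s^2\tilde RU-\frac{\tilde R\tilde\cJ^*r}\delta\\
&=\xi+s^2(\tilde R-R)PZ+s^2\tilde R(U-PZ)-\frac{\tilde R\tilde\cJ^*r}\delta .
\end{aligned}
\end{equation}
By \eqref{e.U} and \eqref{e.resolvent}, the last two terms have $\|\cdot\|_2$-norm at most $C\sqrt{NV}\,\delta^\alpha/s$.

\begin{Claim}
$\|s^2(\tilde R-R)PZ\|_2\le C\sqrt{NV}\,\delta^\alpha/s$.
\end{Claim}

\begin{proof}[Proof of the claim]
Let $\Gamma=\tilde\cJ-\cJ$ and $\xi'=s\cJ RPZ$. The resolvent identity reads $\tilde R-R=-\tilde R(\tilde\cJ^*\Gamma+\Gamma^*\cJ)R$. Hence
$$s^2(\tilde R-R)PZ=-\tilde R\tilde\cJ^*\Gamma\xi-s\tilde R\,\Gamma^*\xi',$$
and by \eqref{e.resolvent} this vector has length at most $s^{-1}(|\Gamma\xi|+|\Gamma^*\xi'|)$.

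Given $X$, the vectors $\xi$ and $\xi'$ are centered Gaussian with covariance at most $\Id$. So their blocks have fourth moments at most $3b^2$. By \eqref{e.reg} and \eqref{e.U},
$$|(\Gamma\xi)_{n,i}|\le\sum_{j,k}w_L(i-j)w_L(i-k)\,(2\delta|Z_{n,k}|)^\alpha\,|\xi_{n,j}| .$$
The Minkowski and Cauchy--Schwarz inequalities give $\|(\Gamma\xi)_{n,i}\|_2\le C\delta^\alpha$; no independence is needed. The block $(\Gamma^*\xi')_{n,j}$ is bounded by the same expression, summed over $i$ and $k$, with $\xi'_{n,i}$ in place of $\xi_{n,j}$. So it obeys the same estimate. Summing the squares over the blocks proves the claim.
\end{proof}

Since $P$ commutes with $R$, and $0\le s^2R\le\Id$,
$$\|\xi\|_2^2\le\EE\,\tr(s^2RP)=dV+\EE\,\tr\big(s^2(JJ^*+s^2)^{-1}\big)\le2dNV .$$
By \eqref{e.error}, $e(\delta)\le\big(\|\xi\|_2+C\sqrt{NV}\,\delta^\alpha/s\big)^2$. Expanding the square and using $\delta^\alpha/s\le1$ completes the proof.
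\end{proof}

\begin{Lemma}\label{l.det}
We have $\displaystyle\frac12\log\frac{\det(JJ^*+\Id)}{\det JJ^*}\le\Delta_N(X_0)+dNV$.
\end{Lemma}

\begin{proof}
Row operations of determinant one transform $J$ into $v\mapsto(v_n-Df^n(X_0)v_0)_{1\le n\le N}$. Let $B$ be the map $v_0\mapsto(Df^n(X_0)v_0)_{1\le n\le N}$. Then
$$\det JJ^*=\det(\Id+BB^*)=\det(\Id+B^*B)\ge\det\big(\Id+Df^N(X_0)^*Df^N(X_0)\big)\ge e^{2\Psi(Df^N(X_0))}.$$
The diagonal blocks of $JJ^*+\Id$ are $2\Id+Df(X_n)Df(X_n)^*$, and their determinants are at most $3^{dV}e^{2\Psi(Df(X_n))}$. By Fischer's inequality, the determinant of a positive definite matrix is at most the product of those of its diagonal blocks. As $\frac12\log3<1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.fixed}]
With $C$ as in Proposition \ref{p.denoise}, choose $\delta_*<1$ such that $C\delta_*^{\alpha-\beta}\le\alpha-\beta$. Take $N$ so large that $\delta_N<\delta_*$ and Corollary \ref{c.micro} applies. We use \eqref{e.immse} between $\delta_N$ and $\delta_*$, and bound $e(t)$ by Proposition \ref{p.denoise} with $s=t^\beta$. For each eigenvalue $\lambda>0$ of $JJ^*$,
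$$\int_0^1\frac{t^{2\beta}}{\lambda+t^{2\beta}}\,\frac{dt}t=\frac1{2\beta}\log\frac{\lambda+1}\lambda .$$
Summing over $\lambda$ and using Lemma \ref{l.det}, we get
$$I(\delta_N)\le I(\delta_*)+dV\log\frac1{\delta_N}+\frac1\beta\Big(\int\Delta_N\,d\nu+dNV\Big)+NV .$$
Bound $I(\delta_*)$ from above by Lemma \ref{l.compare}. Bound $I(\delta_N)$ from below by Lemma \ref{l.compare} and Corollary \ref{c.micro}. The terms in $\log\delta_N$ cancel, and the stated inequality remains.
\end{proof}

\subsection{Entropy of the limit empirical measure}

\begin{proof}[Proof of Theorem \ref{t.limit}]
The measure $\mu$ is invariant. By \eqref{e.average} with $q=T_k$ and the continuity of $\Sigma_p$, we have $\chi\le\Sigma_p(\mu)/p$ for all $p$. Hence $\chi\le\Sigma^+(\mu)$.

Fix $\beta\in(0,\alpha)$ and integers $p,q\ge1$. We apply Theorem \ref{t.fixed} to the lattice map $F^q$, with $\nu=m_L$ and $N=\lfloor(T_k-1)/q\rfloor$. We choose $\cP$ of diameter at most $\delta_*$, with null boundary as in Lemma \ref{l.folner}. The itinerary under $F$ during $[0,T_k)$ determines the itinerary under $F^q$ during $[0,N]$. Divide by $V$ and let $L\to\infty$. Since $m$ has full dimension and $\log(1/\eta_N)$ is proportional to $N$, we obtain, as $k\to\infty$,
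\begin{align*}
\limsup_L\frac1VH_{m_L}\big(\cP^{[0,T_k)\times\Lambda}\big)\ge{}&\Big(1+\frac1\beta\Big)\Sigma_{Nq}(m)-\frac1\beta\sum_{j<N}\Sigma_q(F^{jq}_*m)\\
&-\Big(2+\frac d\beta\Big)N-o(N).
\end{align*}
Here $\Sigma_n$ refers to $F$, and so does the constant $K$ below. By \eqref{e.subadd} and \eqref{e.average},
$$\Sigma_{Nq}(m)\ge\Sigma_{T_k}(m)-qd\log K,\qquad
\sum_{j<N}\Sigma_q(F^{jq}_*m)\le\frac{T_k}p\,\Sigma_p\big(m^{(T_k)}\big)+2Npd\log K .$$
Divide by $T_k$ and let $k\to\infty$. Lemma \ref{l.folner} gives
$$h(\mu)\ge\Big(1+\frac1\beta\Big)\chi-\frac{\Sigma_p(\mu)}{\beta p}-\frac1q\Big(2+\frac{d+2pd\log K}\beta\Big).$$
Let $q\to\infty$, then $p\to\infty$, then $\beta\to\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.expanding}]
The matrix $A^*A$ has $(b-d)V$ zero eigenvalues, and its other eigenvalues are bounded below by some $c>0$. Apply Lemma \ref{l.volume} with $u(t)=\frac12\log\max(t,c)$ and subtract a constant. We get a continuous function $\varphi$ such that $V^{-1}\int\log|\det Df_L|\,d\nu_L\to\int\varphi\,d\nu$ whenever $\bar\nu_L\to\nu$.

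Now $\Psi(B)=\log|\det B|+\Psi(B^{-1})$, and $\log|\det|$ is additive along orbits. So the hypothesis on $\mu$ says that $\Sigma^+(\mu)=\int\varphi\,d\mu$. The same identity gives $\Sigma_T(m)\ge T\int\varphi\,dm^{(T)}$. Hence $\chi=\Sigma^+(\mu)$, and $h(\mu)\ge\Sigma^+(\mu)$ by Theorem \ref{t.limit}. The opposite inequality is Proposition \ref{p.ruelle} below.
\end{proof}

\section{The entropy formula}

For the upper bound we adapt Ruelle's counting argument \cite{Rue78}, with constants that are only exponential in the volume.

\begin{Proposition}\label{p.ruelle}
Every invariant measure $\mu$ satisfies $h(\mu)\le\Sigma^+(\mu)$.
\end{Proposition}

\begin{proof}
Replacing $F$ by $F^q$ multiplies the space-time entropy by $q$ \cite{Con72}, and replaces $\Sigma_1$ by $\Sigma_q$. So it suffices to prove $h(\mu)\le\Sigma_1(\mu)+C_M$ for every lattice map. Take $\delta$ so small that $K(\sqrt b\,\delta)^{1+\alpha}\le\delta$, and put $\cR_n=\cQ_\delta^{\{n\}\times\Lambda}$.

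\begin{Claim}
For $x\in M^\Lambda$, the set $\cR_0(x)\cap M^\Lambda$ meets at most $C_M^Ve^{\Psi(Df(x))}$ atoms of $\cR_1$.
\end{Claim}

\begin{proof}[Proof of the claim]
By \eqref{e.iterates}, every cube of the grid $\delta\ZZ^{bV}$ which meets $f(\cR_0(x)\cap M^\Lambda)$ is contained in the ellipsoid
$$f(x)+\{A(x)v+v':\ |v|^2+|v'|^2\le5b\delta^2V\}.$$
Its volume is $\det(\Id+A(x)A(x)^*)^{1/2}$ times that of a ball of radius $\delta\sqrt{5bV}$ in $\RR^{bV}$. The first factor is at most $2^{dV/2}e^{\Psi(Df(x))}$, and the second is at most $(10\pi e\delta^2)^{bV/2}$. Each cube has volume $\delta^{bV}$.
\end{proof}

For $x\in\Omega$, let $x^L$ be the periodic configuration equal to $x$ on $\Lambda$. By uniform continuity, $|F(x)_i-F(x^L)_i|\le\delta$ for all $i\in\Lambda$ outside a boundary layer of $o(V)$ sites. So the atom $\cR_1(x^L)$ determines $\cR_1(x)$ up to $3^{bV}(\#\cQ_\delta)^{o(V)}$ choices. With the claim, we obtain
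$$H_\mu(\cR_1|\cR_0)\le\int\Psi(Df)\,d\mu_L+C_MV+o(V).$$
By invariance, $H_\mu(\cQ_\delta^{[0,L)\times\Lambda})\le H_\mu(\cR_0)+L\,H_\mu(\cR_1|\cR_0)$. Dividing by $LV$ gives $h(\mu,\cQ_\delta)\le\Sigma_1(\mu)+C_M$. Finally $h(\mu,\cQ_\delta)\to h(\mu)$ as $\delta\to0$, because the diameter of $\cQ_\delta$ tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.pesin}]
The inequality is Proposition \ref{p.ruelle}. If $\mu$ has full dimension, apply Theorem \ref{t.limit} with $m=\mu$ and $T_k=k$. Then $\chi=\Sigma^+(\mu)$, so $h(\mu)\ge\Sigma^+(\mu)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.rings}]
The measures $\bar\nu_L$ are invariant, hence so is $\mu$. Ruelle's inequality for $f_L$ and subadditivity give $h_{\nu_L}(f_L)\le\frac1n\int\Psi(Df_L^n)\,d\nu_L$ for every $n$. By Lemma \ref{l.volume}, $\limsup_LV^{-1}h_{\nu_L}(f_L)\le\Sigma_n(\mu)/n$. The right side tends to $\Sigma^+(\mu)$, which equals $h(\mu)$ by Theorem \ref{t.pesin}.
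\end{proof}

\section{Coupled standard maps}

In this last section we prove Corollary \ref{c.standard}. We embed the flat torus $M$ isometrically in $\RR^4$. The map \eqref{e.chain} is smooth and has finite range. It is the composition of two shears, so it preserves the Haar measure, both on $\Omega$ and on $M^\Lambda$. By Theorem \ref{t.pesin} it is enough to estimate $\Sigma^+(\mu)$.

The derivative of the first shear is given by a symmetric $L\times L$ matrix of norm at most $|a|+4|\kappa|$. Diagonalizing this matrix shows that $\Psi\le L\log(1+|a|+4|\kappa|)$ for this shear. For the second shear, $\Psi\le L\log2$. Since $\Sigma^+(\mu)\le\Sigma_1(\mu)$, the upper bound follows.

For the lower bound we use the coefficients on the edge of the light cone, in the spirit of Herman's bound by a leading coefficient \cite{Her83}. Let $(u_{t,i},v_{t,i})$ be the state of site $i$ at time $t$. It depends only on the initial state of the sites within distance $t$ of $i$. In the expression of $u_{n,i}$ in terms of the state at time $n-1$, only $u_{n-1,i+1}$ depends on the initial state of site $i+n$. By induction on $n$, for $L>2n$,
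$$\frac{\partial u_{n,i}}{\partial u_{0,i+n}}=\prod_{t=0}^{n-1}\kappa\cos\big(u_{t,i+n-t}-u_{t,i+n-t-1}\big).$$
Consider the submatrix $(\partial u_{n,i}/\partial u_{0,j})$ of $Df_L^n$ with $n\le i<L-n$ and $2n\le j<L$. It is square of size $L-2n$, and its entries vanish for $j>i+n$. So it is triangular, with the above products on its diagonal.

Any minor of $Df_L^n$ has modulus at most $e^{\Psi(Df_L^n)}$. By the invariance of the Haar measure, each angle in the products is uniformly distributed, and $\log|\cos|$ has mean $-\log2$. Therefore
$$\int\Psi(Df_L^n)\,d\mu_L\ge(L-2n)\,n\log(|\kappa|/2).$$
Hence $\Sigma_n(\mu)\ge n\log(|\kappa|/2)$ for every $n$. This completes the proof. \qed

\section*{Appendix}

We prove Lemma \ref{l.volume}, which gives the existence of the volume limit defining $\Sigma_n$.

\begin{proof}[Proof of (a)]
Let $g$ be a continuous function of finitely many coordinates, and let $x^L$ be the periodic configuration equal to $x$ on $\Lambda$. For all but $o(V)$ sites $i\in\Lambda$, we have $g(\sigma^ix^L)=g(\sigma^ix)$ for every $x$. As $m$ is shift-invariant, $\int g\,d\bar m_L\to\int g\,dm$. Such functions are dense in $\mathcal C(\Omega)$.
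\end{proof}

\begin{proof}[Proof of (b)]
For $x\in\Omega$, let $\mathbf A(x)$ be the infinite block matrix $(A_{ij}(x))$ associated with the lattice map $F^n$, and put $\mathbf B(x)=\mathbf A(x)^*\mathbf A(x)$. Its blocks are continuous in $x$, decay exponentially away from the diagonal, and satisfy $\mathbf B(x)_{ij}=\mathbf B(\sigma^ix)_{0,j-i}$. The same holds for $u(\mathbf B)$ when $u$ is a polynomial.

If $x$ is $L$-periodic, summing the blocks over the classes $j'\equiv j$ commutes with products and adjoints. It turns $\mathbf A(x)$ into $A^n(x)$. So, for a polynomial $u$ and $\psi(x)=\tr u(\mathbf B(x))_{00}$,
$$\frac1V\tr u\big(A^n(x)^*A^n(x)\big)=\frac1V\sum_{i\in\Lambda}\psi(\sigma^ix)+o(1)$$
uniformly in $x\in M^\Lambda$. The error comes from the blocks with $j'\equiv i$ and $j'\ne i$. Integrating with respect to $\nu_L$ proves (b) for polynomials.

The spectra of $\mathbf B(x)$ on $\ell^2$ and of $A^n(x)^*A^n(x)$ lie in a compact interval independent of $x$ and $L$. Changing $u$ by at most $\varepsilon$ on this interval changes both $\psi$ and the normalized trace by at most $b\varepsilon$. The general case follows from Weierstrass' theorem.
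\end{proof}

\end{document}
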